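\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\sS}{{\mathsf S}}
\def\im{{\rm i}}

\numberwithin{equation}{section}

\begin{document}

\title{Selection of small standing waves of the 1--D NLS with a trapping potential, without a Fermi golden rule hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
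We study a nonlinear Schr\"odinger equation on the line whose potential is a compactly supported measure. We assume that there are two bound states, that the second harmonic lies in the continuous spectrum, and that the threshold is not a resonance. We prove that if the nonlinearity is a sum of powers and is not a polynomial, then every solution which is small in $H^1$ converges locally to a single standing wave. There is no Fermi golden rule hypothesis and no lower bound on the powers. The reason is that a superposition of two bound states vanishes at isolated points of space--time. At these points the nonlinearity is singular, and it emits radiation which nothing can cancel.
\end{abstract}

\section{Introduction}

The subject of this paper is the long time behavior of the small solutions of
\begin{equation}\label{nls}
\im \dot u=Hu+f(u),\qquad f(u)=g(|u|^2)u,\qquad u(0)=u_0\in H^1(\R,\C).
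\end{equation}
Here $H=-\partial_x^2+V$ is defined by its quadratic form on $H^1$, and $V$ is a finite real measure with compact support in $(-R,R)$. The nonlinearity is a finite sum of powers with arbitrary signs,
\begin{equation}\label{g}
g(\rho)=\sum_{l=1}^Lc_l\rho^{p_l},\qquad 0<p_1<\dots<p_L,\quad c_l\in\R\setminus\{0\}.
\end{equation}
We will refer to the following conditions on $H$.
\begin{itemize}
\item[(H1)] $H$ has exactly two eigenvalues $-\omega_1<-\omega_2<0$, and the only bounded solution of $H\phi=0$ is $\phi=0$.
\item[(H2)] $\omega_1/(\omega_1-\omega_2)$ is not an integer.
\item[(H3)] $2\omega_2<\omega_1$.
\end{itemize}
Condition (H3), which implies (H2), is the classical condition of Soffer and Weinstein \cite{SW} and of Tsai and Yau \cite{TY}.

\begin{remark}
The model nonlinearity is $f(u)=\pm|u|^{2p}u$. Another example is $f(u)=|u|^2u-|u|u$. For the potential one can take $V=-\delta(x-d)-\delta(x+d)$ with $1<d\le 3/2$. In this case $\sqrt{\omega_1}$ and $\sqrt{\omega_2}$ are the positive roots of $2k=1\pm e^{-2kd}$. Thus $\omega_1>1/4$ and $\omega_2<1/9$, and (H1) and (H3) hold.
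\end{remark}

If $\epsilon=\|u_0\|_{H^1}$ is small, \eqref{nls} has a unique global solution. Mass and energy are conserved and $\|u(t)\|_{H^1}\le C\epsilon$ for all $t$, see \cite[Chapter 3]{Caz}. We fix some notation.
\begin{itemize}
\item $(u,v)=\int u\overline v\,dx$, and $\phi_1>0$, $\phi_2$ are real normalized eigenfunctions of $H$.
\item $\alpha=\min(2p_1,1)$ and $s=\alpha/4$.
\item $\chi_\pm$ are smooth functions with $\chi_++\chi_-=1$, $\chi_+=0$ for $x\le R$ and $\chi_+=1$ for $x\ge R+1$.
\item On $\T=\R/2\pi\Z$ we set $D_1=1+\im\partial_\theta$ and $D_2=-\im\partial_\theta$. These operators multiply $e^{\im n\theta}$ by $1-n$ and by $n$.
\end{itemize}

Acting on the linear solution $z_1e^{\im\omega_1t}\phi_1+z_2e^{\im\omega_2t}\phi_2$, the nonlinearity produces the frequencies $(1-n)\omega_1+n\omega_2$. The negative ones correspond to the continuous spectrum. The response at such a frequency can be made to decay at $+\infty$ or at $-\infty$, but in general not at both. The next proposition, proved in the appendix, keeps both choices.

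\begin{proposition}[Profiles]\label{prop:profile}
Assume (H1) and (H2). There are $\epsilon_1,\gamma,c_0,C>0$ such that to every $z=(r_1e^{\im\vartheta_1},r_2e^{\im\vartheta_2})\in\C^2$ with $|z|<\epsilon_1$ one can associate real numbers $\varpi_j=\varpi_j(r_1,r_2)=\omega_j+O(|z|^\alpha)$ and two functions of $x$,
\[
\Phi^\pm[z]=z_1\phi_1+z_2\phi_2+\Psi^\pm[z],
\]
with the properties below. We set
\[
\Phi=\chi_+\Phi^++\chi_-\Phi^-,\qquad h=\Phi^+-\Phi^-,\qquad \sS_tz=(e^{\im\varpi_1t}z_1,e^{\im\varpi_2t}z_2).
\]
\begin{itemize}
\item[(i)] $\im\partial_t\Phi^\pm[\sS_tz]=H\Phi^\pm[\sS_tz]+f(\Phi[\sS_tz])$.
\item[(ii)] $\Psi^\pm[z]=e^{\im\vartheta_1}W^\pm(\vartheta_2-\vartheta_1,x)$. The functions $W^\pm(\theta,x)$ depend on $(r_1,r_2)$, have real Fourier coefficients in $\theta$, and satisfy for $j=1,2$
\begin{equation}\label{Wbound}
\|D_jW^\pm(\cdot,x)\|_{H^{s+1/2}(\T)}+\|\partial_xD_jW^\pm(\cdot,x)\|_{H^{s}(\T)}\le C|z|^\alpha r_je^{\mp\gamma x}.
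\end{equation}
The $n$-th coefficients of $W^+$ and $W^-$ coincide unless
\[
\mu_n:=(1-n)\varpi_1+n\varpi_2\le-4c_0 .
\]
\item[(iii)] We have $|\Psi^\pm[z]-\Psi^\pm[z']|\le C(|z|+|z'|)^\alpha e^{\mp\gamma x}|z-z'|$ and
$|\sS_tz-\sS_tz'|\le(1+|t|)|z-z'|$.
\end{itemize}
\end{proposition}

Since $D_1+D_2=1$, \eqref{Wbound} gives $|\Psi^\pm|+|\partial_x\Psi^\pm|\le C|z|^{1+\alpha}e^{\mp\gamma x}$. So $\Phi[z]$ decays exponentially in both directions. If the mismatch $h[\sS_tz]$ vanishes for all $t$, then $\Phi[\sS_tz]$ solves \eqref{nls}. By \eqref{Wbound} this happens when $z_1z_2=0$, and we obtain the two families of standing waves $e^{\im\varpi_jt}Q_j[r]$, where
\[
Q_1[r]=\Phi[(r,0)],\qquad Q_2[r]=\Phi[(0,r)],\qquad r\ge0 .
\]
A solution $\Phi[\sS_tz]$ with $z_1z_2\ne0$ would be a \textit{breather}. Our first theorem says that breathers are the only obstruction to convergence to standing waves.

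\begin{theorem}\label{thm:1}
Assume (H1) and (H2), and let $g$ be as in \eqref{g}. There are $\epsilon_0,a,C>0$ such that for $\epsilon=\|u_0\|_{H^1}<\epsilon_0$ we can write
\begin{equation}\label{dec}
u(t)=\Phi[z(t)]+\xi(t),\qquad (\xi(t),\phi_1)=(\xi(t),\phi_2)=0,
\end{equation}
with $|z(t)|+\|\xi(t)\|_{H^1}\le C\epsilon$ and
\begin{equation}\label{L2t}
\int_0^\infty\|e^{-a|x|}\xi(t)\|_{H^1}^2\,dt\le C\epsilon^2 .
\end{equation}
As $t\to+\infty$, $\xi(t)\to0$ locally uniformly and $\|\Phi[z(t)]\|_{L^2}$ has a limit. Every limit point $z_*$ of $z(t)$ satisfies $h[\sS_tz_*]=0$ for all $t$.
\end{theorem}

The main result is the following.

\begin{theorem}\label{thm:2}
Assume (H1) and (H3), and suppose that at least one exponent $p_l$ in \eqref{g} is not an integer. There is $\epsilon_0>0$ such that for every $u_0$ with $\|u_0\|_{H^1}<\epsilon_0$ there exist $j\in\{1,2\}$, $r_+\ge0$ and a real function $\vartheta(t)$ with
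\begin{equation}\label{selection}
u(t)-e^{\im\vartheta(t)}Q_j[r_+]\to0\quad\text{locally uniformly in $x$, as $t\to+\infty$.}
\end{equation}
If moreover $p_1\ge2$, there is $u_+\in L^2$ such that
\begin{equation}\label{scatt}
\lim_{t\to+\infty}\|u(t)-e^{\im\vartheta(t)}Q_j[r_+]-e^{\im t\partial_x^2}u_+\|_{L^2}=0 .
\end{equation}
\end{theorem}

Our starting point is the paper of Cuccagna and Maeda \cite{CM19}. They treat a single trapping $\delta$ potential, which has one bound state. With the commutator method of Kowalczyk, Martel and Mu\~noz \cite{KMM1,KMM2} they prove an estimate like \eqref{L2t} for all $p>0$, and the selection of a standing wave for $p>1/2$. Other results on the line with one eigenvalue are in \cite{Miz,MMS,Chen,CM24}.

A second eigenvalue changes the problem, because the linear equation then has quasi--periodic solutions, which the nonlinearity must destroy. Since the work of Sigal \cite{Sigal} and of Buslaev and Perelman \cite{BP}, this has been deduced from the \textit{nonlinear Fermi golden rule}, that is, from the non vanishing of certain oscillatory integrals. The golden rule is a hypothesis in \cite{SW,TY,CM15,CM21}, and in \cite{CM22}, which treats the cubic equation on the line and is the closest result to ours. It is expected to hold generically, and it has been checked by computation for particular equations, as in \cite{KMM1,Martel}. For low powers there is a further difficulty. If $f(u)=\pm|u|^{2p}u$, the coefficient which should damp the excited mode near the ground state is a multiple of $\int\phi_1^{2p-1}\phi_2^2\,e\,dx$, with $e$ a generalized eigenfunction. This integral diverges when $(1-2p)\sqrt{\omega_1}\ge2\sqrt{\omega_2}$.

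To our knowledge, Theorem \ref{thm:2} is the first selection theorem for a translation invariant nonlinearity which holds for \textit{every} potential in an open class with more than one eigenvalue, with no condition of golden rule type. It also seems to be the first one with two eigenvalues that covers arbitrarily low powers. For nonlinearities concentrated at a point, unconditional attraction was obtained by Komech and Komech \cite{KK} with a different argument, based on the Titchmarsh convolution theorem.

We do not show that any given golden rule coefficient is nonzero. We show that the infinitely many coefficients, which are encoded in $h$, cannot all vanish. The two eigenfunctions decay at different rates, so a breather must have zeros however small one of its components is, possibly very far from the potential. At a zero the nonlinearity is singular, and this singularity determines the radiation at high frequency. That radiation is governed by singularities is a familiar idea from the study of Klein--Gordon breathers \cite{SK,GGSZ}. There the singularities are complex and the radiation is exponentially small. Here they are real, and the leading term can be computed.

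This part of the argument needs no smallness and no spectral hypothesis, so we state it separately. We call a zero of $U:\T\times\R\to\C$ \textit{transversal} if $U$ is differentiable at that point and $\partial_\theta U$, $\partial_xU$ are linearly independent over $\R$.

\begin{theorem}\label{thm:3}
Let $V$ be any finite real measure with compact support, possibly zero, and suppose that some $p_l$ is not an integer. Let $e^{\im\varpi t}U(-\lambda t,x)$, with $\varpi\in\R$, $\lambda>0$ and $U\in C(\T\times\R)$, be a solution of \eqref{nls}. Assume that for some $k,c,C>0$ and $\varsigma\in(0,1)$
\begin{equation}\label{hypU}
\begin{aligned}
\|U(\cdot,x)\|_{C^{1+\varsigma}(\T)}&\le Ce^{-k|x|}&&\text{for all }x,\\
|U(\theta,x)|&\ge ce^{-k|x|}&&\text{for large }|x| .
\end{aligned}
\end{equation}
If all the zeros of $U$ are transversal, then $U$ has no zeros.
\end{theorem}

Three limitations should be pointed out. We do not prove selection when $g$ is a polynomial. We do not treat three or more eigenvalues. Finally, without (H3) we only have Theorem \ref{thm:1}: the higher harmonics may then decay more slowly than $\phi_2$, and we cannot exclude that they create non transversal zeros.

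The three theorems are proved in Sections \ref{sec:1}, \ref{sec:2} and \ref{sec:3} respectively. Section \ref{sec:3} does not depend on the other two, except for \eqref{f1} and Lemma \ref{lem:green}. The profile $\Phi$ is a version, exact to all orders, of the refined profiles of \cite{CM21}. The way in which we couple a virial estimate with a smoothing estimate follows \cite{CM22}.

\section{Proof of Theorem \ref{thm:1}}\label{sec:1}

\subsection{Notation and coordinates}

As a map of $\R^2$, $f$ is $C^1$ with $f'(0)=0$, and $f'$ is H\"older continuous of exponent $\alpha$ on bounded sets. Hence, for bounded arguments,
\begin{equation}\label{f1}
|f(u)-f(v)|\le C(|u|+|v|)^\alpha|u-v|,\qquad |f(u+v)-f(u)-f(v)|\le C|u|^\alpha|v| .
\end{equation}
Multiplication by a $C^\alpha$ function is bounded on $H^s(\T)$, so we also have
\begin{equation}\label{f2}
\|f'(U)W\|_{H^s(\T)}\le C\|U\|_{C^1(\T)}^\alpha\|W\|_{H^s(\T)}\quad\text{if }\|U\|_{C^1(\T)}\le1 .
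\end{equation}
By (H2) we can fix $c_0>0$ with $5c_0\le\omega_1-\omega_2$ and $5c_0\le|(1-n)\omega_1+n\omega_2|$ for all $n\in\Z$. We set
\[
\gamma=\sqrt{c_0}/4,\qquad a=\alpha\gamma/4,\qquad I=[-R-2,R+2],\qquad J=[R,R+1].
\]
The next lemma collects standard facts on ordinary differential equations. Its proof is recalled in the appendix.

\begin{lemma}\label{lem:green}
Assume (H1).
\begin{itemize}
\item[(a)] For $\mu=-\kappa^2\le-c_0$ let $G_\mu^\pm(x,x')$ be the fundamental solution of $H+\mu$ supported in $\pm(x'-x)\ge0$. Then $\kappa|G_\mu^\pm|+|\partial_xG^\pm_\mu|\le C$. Moreover $(H+\mu)e=0$ has a solution $e_\mu$ with $|e_\mu(x)-e^{\im\kappa x}|\le C/\kappa$ on $\R$.
\item[(b)] For $\mu\ge c_0$ let $G^+_\mu=G^-_\mu$ be the kernel of $(H+\mu)^{-1}$, composed with the projection on $\phi_j^\perp$ if $|\mu-\omega_j|\le c_0$. Then $\mu^{1/2}|G_\mu^\pm|+|\partial_xG^\pm_\mu|\le Ce^{-2\gamma|x-x'|}$.
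\item[(c)] If $\mu\in\R$, $y\in H^1$ has compact support and $(H+\mu)y=F\in L^1$, then
\[
\|y\|_{H^1(I)}\le C\big(\|F\|_{L^1}+|(y,\phi_1)|+|(y,\phi_2)|\big),
\]
with $C$ independent of $\mu$ and of the support.
\end{itemize}
For large $|\mu|$, (a) and (b) hold without (H1).
\end{lemma}

The orthogonality conditions in \eqref{dec} read $z_j=(u,\phi_j)-(\Phi[z]-z_1\phi_1-z_2\phi_2,\phi_j)$. By Proposition \ref{prop:profile}(iii) this is a contraction problem for $z$. It has a unique small solution, which is a Lipschitz function of $(u,\phi_1)$ and $(u,\phi_2)$. So \eqref{dec} holds, $z(t)$ is Lipschitz, and $|z|+\|\xi\|_{H^1}\le C\epsilon$.

Set $\nu_j=\dot z_j-\im\varpi_jz_j$. Differentiating $\tau\mapsto\sS_{t'-\tau}z(\tau)$ and using (iii), we get
\begin{equation}\label{drift}
|z(t')-\sS_{t'-t}z(t)|\le(1+|t'-t|)\Big|\int_t^{t'}|\nu|\,d\tau\Big| .
\end{equation}
Let $\xi^\pm=u-\Phi^\pm[z]$, so that $\xi=\chi_+\xi^++\chi_-\xi^-$ and $\xi^--\xi^+=h$. By Proposition \ref{prop:profile}(i),
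\begin{equation}\label{xipm}
\im\dot\xi^\pm=H\xi^\pm+f(u)-f(\Phi)-\im\sum_j\nu_j\phi_j-\im\cM^\pm ,
\end{equation}
where $\cM^\pm=\frac d{dt}\Psi^\pm[z(t)]-\frac{d}{d\tau}\Psi^\pm[\sS_\tau z(t)]\big|_{\tau=0}$. By (iii),
\begin{equation}\label{Mbound}
|\cM^\pm|\le C\epsilon^\alpha|\nu|e^{\mp\gamma x}.
\end{equation}
With $\cM=\chi_+\cM^++\chi_-\cM^-$ we obtain
\begin{equation}\label{xi}
\begin{aligned}
\im\dot\xi&=H\xi+f(\xi)+F,\\
F&=f(u)-f(\Phi)-f(\xi)-\im\sum_j\nu_j\phi_j-\im\cM+[H,\chi_+]h .
\end{aligned}
\end{equation}

Let $\varrho$ be smooth, equal to $0$ on $[-R,R]$ and to $1$ outside $[-R-1,R+1]$. For a large $A$, to be fixed later, we define
\[
v=\varrho\xi,\qquad\zeta_A=e^{-|x|/A},\qquad w=\zeta_Av,
\]
\[
\cN(t)=\|w'\|_{L^2}+\|\xi\|_{H^1(I)},\qquad \cH(t)=\|h[z(t)]\|_{H^1(J)} .
\]
Both $\cN$ and $\cH$ are $O(\epsilon)$. In this section constants do not depend on $A$ unless they are written $C_A$. Since $|w(x)|\le|x|^{1/2}\|w'\|_{L^2}$,
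\begin{equation}\label{hardy}
\|e^{-a|x|}\xi\|_{H^1}+\|\xi'\|_{L^2(|x|\le2A)}+A^{-1}\|\xi\|_{L^2(|x|\le2A)}\le C\cN .
\end{equation}
Pairing \eqref{xi} with $\phi_j$ and using \eqref{f1} and \eqref{Mbound}, we bound $\nu$, and then $F$:
\begin{equation}\label{nuF}
|\nu|+\|e^{2a|x|}F\|_{L^2}\le C(\epsilon^\alpha\cN+\cH).
\end{equation}
We fix $T>3$ and write $\|\cdot\|_T$ for the norm of $L^2(0,T)$.

\subsection{The commutator method}

Away from the potential we use the virial argument of \cite{KMM1,KMM2}, in the form it has in \cite{CM19}.

\begin{lemma}\label{lem:virial}
If $A^2\epsilon^\alpha$ is small, then
\[
\big\|\|w'\|_{L^2}\big\|_T\le C\Big(A^{1/2}\epsilon+\big\|\|\xi\|_{H^1(I)}\big\|_T+\epsilon^\alpha\|\cN\|_T+\|\cH\|_T\Big).
\]
\end{lemma}

\begin{proof}
We have $\im\dot v=-v''+f(v)+F_1$ with $F_1=\varrho F+2\varrho'\xi'+\varrho''\xi+\varrho f(\xi)-f(v)$. By \eqref{nuF},
\begin{equation}\label{F1}
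\|e^{2a|x|}F_1\|_{L^2}\le C\big(\|\xi\|_{H^1(I)}+\epsilon^\alpha\cN+\cH\big).
\end{equation}
Let $\psi_A=\int_0^x\zeta_A^2$ and $\mathcal J=\Im\int\psi_A\overline vv'dx$, so that $|\mathcal J|\le CA\epsilon^2$. Set $P(\rho)=\rho g(\rho)-\int_0^\rho g$. Since $v$ vanishes near $0$, integration by parts (after a mollification in $x$) gives
\[
\dot{\mathcal J}=2\|w'\|_{L^2}^2+\int\zeta_A^2P(|v|^2)\,dx+\Re\int\overline{F_1}\,(2\psi_Av'+\psi_A'v)\,dx .
\]
As $|\psi_A|\le|x|$, the last term is at most $C\|e^{2a|x|}F_1\|_{L^2}\|w'\|_{L^2}$. Next, $|P(|v|^2)|\le C|v|^{2+\alpha}$. Integrating by parts on each half line,
\[
\begin{aligned}
B:=\int\zeta_A^2|v|^{2+\alpha}dx=\int e^{\alpha|x|/A}|w|^{2+\alpha}dx&\le CA\int\zeta_A|v|^{1+\alpha}|w'|\,dx\\
&\le CA\epsilon^{\alpha/2}B^{1/2}\|w'\|_{L^2}.
\end{aligned}
\]
Hence $B\le CA^2\epsilon^\alpha\|w'\|_{L^2}^2$, and the lemma follows by integrating in time.
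\end{proof}

\subsection{The mismatch and the region near the potential}

Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\chi_A=\chi(\cdot/A)$. Let $\eta\in C_c^\infty(0,T)$ be equal to $1$ on $[1,T-1]$, with $0\le\eta\le1$ and $|\eta'|\le2$. Inserting $\eta$ changes the norms that we have to estimate by $O(\epsilon)$. We set
\[
\cE=C_A\epsilon+(A^{-1/2}+C_A\epsilon^\alpha)(\|\cN\|_T+\|\cH\|_T).
\]
We write $\widehat y(\mu)=\int e^{-\im\mu t}y\,dt$. The equation $\im\dot y=Hy+F$ becomes $(H+\mu)\widehat y=-\widehat F$. By Minkowski's inequality and Plancherel's theorem,
\begin{equation}\label{mink}
\|\widehat F\|_{L^2_\mu L^1_x}\le C\|F\|_{L^1_xL^2_t}.
\end{equation}
The next lemma takes the place of the usual Fermi golden rule estimate.

\begin{lemma}\label{lem:mismatch}
$\|\cH\|_T\le C\cE$.
\end{lemma}

\begin{proof}
We estimate $\widehat{\eta h}$ in $L^2_\mu H^1(J)$, separately in two ranges of $\mu$.

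\textit{Frequencies $\mu\le-c_0$.} By \eqref{xipm}, the functions $y^\pm=\eta\chi_A\xi^\pm$ solve
\[
\im\dot y^\pm=Hy^\pm-\im\eta\chi_A\sum_j\nu_j\phi_j+F^\pm,
\]
\[
F^\pm=\eta\chi_A\big(f(u)-f(\Phi)-\im\cM^\pm\big)-\eta[H,\chi_A]\xi^\pm+\im\eta'\chi_A\xi^\pm .
\]
Let $\Omega^+=[R,\infty)$ and $\Omega^-=(-\infty,R+1]$. On the intersection of $\Omega^\pm$ with the support of $\chi_A'$ we have $\xi^\pm=\xi$. By \eqref{hardy} and the Cauchy--Schwarz inequality, the commutator has norm at most $CA^{-1/2}\|\cN\|_T$ in $L^1_x(\Omega^\pm)L^2_t$. For the other terms we use \eqref{f1}, \eqref{Mbound}, \eqref{hardy} and \eqref{nuF}. This gives
\begin{equation}\label{Fpm}
\|F^\pm\|_{L^1_x(\Omega^\pm)L^2_t}\le C\cE .
\end{equation}
Since $\widehat y^\pm$ has compact support in $x$, it is recovered from its source by $G_\mu^\pm$. On $J$ we have $\eta h=y^--y^+$, and therefore
\[
\widehat{\eta h}=G^+_\mu\widehat F^+-G^-_\mu\widehat F^--\im\sum_j\widehat{\eta\nu_j}\,(G_\mu^+-G_\mu^-)(\chi_A\phi_j)\quad\text{on }J .
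\]
The first two terms involve $F^\pm$ only on $\Omega^\pm$. In the last one we may replace $\chi_A\phi_j$ by $(\chi_A-1)\phi_j$, because $G_\mu^\pm\phi_j=\phi_j/(\mu-\omega_j)$ for both signs. The function $(\chi_A-1)\phi_j$ has $L^1$ norm at most $CA^{-1/2}$. Lemma \ref{lem:green}(a), together with \eqref{nuF}, \eqref{mink} and \eqref{Fpm}, now gives the bound $C\cE$.

\textit{Frequencies $\mu\ge-c_0$.} Let $m(\mu)$ be smooth, equal to $0$ for $\mu\le-2c_0$ and to $\langle\mu\rangle^{1/2}$ for $\mu\ge-c_0$. Decompose it dyadically, $m=\sum_{i\ge0}m_i$. The convolution kernels $\check m_i$ of the pieces satisfy
\[
\int|\check m_i(\tau)|\,|\tau|\langle\tau\rangle\,d\tau\le C2^{-i/2}.
\]
For this step only, we continue $z$ outside $[0,T]$ by the flow $\sS$. This does not change $\eta h$, and it makes $\nu$ vanish outside $[0,T]$.

By Proposition \ref{prop:profile}(ii), for each $z$ the function $\tau\mapsto h[\sS_\tau z]$ contains only frequencies $\le-4c_0$. So it is annihilated by convolution with $\check m_i$, and
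\[
\check m_i*(\eta h)(t)=\int\check m_i(\tau)\Big(\eta(t-\tau)h[z(t-\tau)]-\eta(t)h[\sS_{-\tau}z(t)]\Big)d\tau .
\]
By Proposition \ref{prop:profile}(iii) and \eqref{drift}, the bracket has norm at most $C|\tau|\langle\tau\rangle(\epsilon+\epsilon^\alpha\|\nu\|_T)$ in $L^2_tL^2(J)$. Summing over $i$,
\begin{equation}\label{hlow}
\|\langle\mu\rangle^{1/2}\widehat{\eta h}\|_{L^2(\mu\ge-c_0)L^2(J)}\le C(\epsilon+\epsilon^\alpha\|\nu\|_T)\le C\cE .
\end{equation}
It remains to bound the derivative. Subtracting the two equations \eqref{xipm} gives $\im\dot h=-h''+\im(\cM^+-\cM^-)$ on $J$. Thus $\widehat{\eta h}''-\mu\,\widehat{\eta h}$ has norm at most $C\cE$ in $L^2_\mu L^2(J)$. We conclude by \eqref{hlow} and the inequality
\[
\|y'\|_{L^2(J)}\le C\big(\langle\mu\rangle^{1/2}\|y\|_{L^2(J)}+\langle\mu\rangle^{-1/2}\|y''\|_{L^2(J)}\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
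$\big\|\|\xi\|_{H^1(I)}\big\|_T\le C\cE$.
\end{lemma}

\begin{proof}
The function $y=\eta\chi_A\xi$ solves
\[
\im\dot y=Hy+\eta\chi_A(f(\xi)+F)-\eta[H,\chi_A]\xi+\im\eta'\chi_A\xi .
\]
As for \eqref{Fpm}, and by \eqref{nuF} and Lemma \ref{lem:mismatch}, the source has norm at most $C\cE$ in $L^1_xL^2_t$. Moreover
\[
|(\chi_A\xi,\phi_j)|=|(\xi,(1-\chi_A)\phi_j)|\le CA^{-1/2}\cN .
\]
We apply Lemma \ref{lem:green}(c) to $\widehat y(\mu)$, take the $L^2_\mu$ norm and use \eqref{mink}.
\end{proof}

\subsection{Closure of the estimates and end of the proof}

Lemmas \ref{lem:virial}--\ref{lem:local} give $\|\cN\|_T+\|\cH\|_T\le C\cE$. We fix $A$ large, then $\epsilon_0$ small, and let $T\to\infty$. With \eqref{nuF} we get
\begin{equation}\label{closed}
\int_0^\infty(\cN^2+\cH^2+|\nu|^2)\,dt\le C\epsilon^2 ,
\end{equation}
which contains \eqref{L2t}. Since $\xi$ is bounded in $H^1$ and Lipschitz in $t$ with values in $H^{-1}$, it tends to $0$ locally uniformly.

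By \eqref{xi}, $\frac d{dt}\|\xi\|_{L^2}^2=2\Im(F,\xi)$. This is integrable by \eqref{hardy}, \eqref{nuF} and \eqref{closed}. Therefore
\[
\|\Phi[z(t)]\|_{L^2}^2=\|u_0\|_{L^2}^2-\|\xi(t)\|_{L^2}^2-2\Re(\Phi[z(t)],\xi(t))
\]
has a limit.

Finally let $z(t_i)\to z_*$ with $t_i\to\infty$. By \eqref{drift} and \eqref{closed}, $z(t_i+t)\to\sS_tz_*$ for each $t$. The function $\|h[z(t)]\|_{L^2(J)}$ is Lipschitz and square integrable, so it tends to $0$. Hence $h[\sS_tz_*]=0$ on $J$ for all $t$. The coefficient of $h[\sS_tz_*]$ at the frequency $\mu_n$ solves $(H+\mu_n)y=0$ and vanishes on $J$, so it vanishes on $\R$. \qed

\section{Proof of Theorem \ref{thm:2}}\label{sec:2}

We first check that a small breather would contradict Theorem \ref{thm:3}. Suppose that $r_1r_2\neq0$, that $|z|\le C\epsilon$, and that $h[\sS_tz]=0$ for all $t$. Then $W^+=W^-=:W$, and the function
\[
U(\theta,x)=r_1\phi_1+r_2\phi_2e^{\im\theta}+W=\sum_na_n(x)e^{\im n\theta}
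\]
yields the solution $e^{\im\varpi_1t}U(-\lambda t,x)$ of \eqref{nls}, with $\lambda=\varpi_1-\varpi_2>0$. Writing $f(U)=\sum b_ne^{\im n\theta}$, we have
\begin{equation}\label{modes}
(H+\mu_n)a_n=-b_n .
\end{equation}
The $a_n$ are real. By (H3), $\mu_n<0$ exactly when $n\ge2$. We set $k_j=\sqrt{\varpi_j}$, so that $k_1>k_2$.

\begin{lemma}\label{lem:zeros}
If $\epsilon$ is small, $U$ satisfies \eqref{hypU} with $k=k_2$ and $\varsigma=s$. It has at least one zero, and all its zeros are transversal.
\end{lemma}

\begin{proof}
By \eqref{Wbound}, $U$ and $\partial_\theta U$ are continuous. By the equation, $\partial_x^2U-VU$ is a bounded function. So $U(\theta,\cdot)$ has one sided derivatives, whose difference at $x$ is $V(\{x\})U(\theta,x)$. It follows that $U$ is differentiable at each of its zeros.

By Sturm's theory, applied to $\phi_2/\phi_1$, the function $\phi_2$ changes sign exactly once. Since $\int\phi_1\phi_2=0$, the Wronskian
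\[
\mathcal W=\phi_1\phi_2'-\phi_1'\phi_2=(\omega_2-\omega_1)\int_{-\infty}^x\phi_1\phi_2
\]
never vanishes. Also $\phi_j(\pm R)\ne0$, because $\phi_j$ is a nonzero exponential on each side of the potential. In the rest of the proof the constants do not depend on $r_1$ and $r_2$.

\textit{Step 1: the region $|x|\le R$.} Write
\[
\widetilde U=e^{-\im\theta}U=r_1\phi_1e^{-\im\theta}+r_2\phi_2+\widetilde W .
\]
By \eqref{Wbound}, $|\partial_\theta\widetilde W|=|D_1W|\le C\epsilon^\alpha r_1$ and $|\widetilde W|+|\partial_x\widetilde W|\le C\epsilon^\alpha(r_1+r_2)$. Since $\widetilde W(0,x)$ is real, $|\Im\widetilde W|\le C\epsilon^\alpha r_1$.

Let $(\theta,x)$ be a zero. The imaginary part of $\widetilde U=0$ gives $e^{-\im\theta}=\pm1+O(\epsilon^\alpha)$. Then $\pm r_1\phi_1+r_2\phi_2=O(\epsilon^\alpha(r_1+r_2))$, and in particular $r_1\le Cr_2$. Therefore at this point
\[
\partial_\theta\widetilde U=r_1\big(\mp\im\phi_1+O(\epsilon^\alpha)\big),\qquad \phi_1\partial_x\widetilde U=r_2\big(\mathcal W+O(\epsilon^\alpha)\big).
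\]
The first number is almost imaginary and the second is almost real, so the zero is transversal.

\textit{Step 2: the region $x\ge R$.} The region $x\le-R$ is treated in the same way. We use $y=x-R\ge0$ as variable, and set
\[
\beta_j=a_{j-1}|_{y=0}\,e^{-k_jy},\qquad\beta=|\beta_1|+|\beta_2|,\qquad E=U-\beta_1-\beta_2e^{\im\theta}.
\]
By \eqref{Wbound}, $a_{j-1}|_{y=0}=r_j(\phi_j(R)+O(\epsilon^\alpha))$. We claim that
\begin{equation}\label{tail}
\|E\|_{C^{1+s}(\T)}+\|\partial_xE\|_{L^\infty(\T)}\le C\epsilon^\alpha\beta .
\end{equation}

For $n\le1$ we solve \eqref{modes} on the half line. The coefficient $a_n$ is the sum of $a_n|_{y=0}\,e^{-\sqrt{\mu_n}y}$ and of the Dirichlet Green's operator applied to $-b_n$. For $n\ge2$ we have $a_n=-G^+_{\mu_n}b_n$. In both cases the kernel $G_n$ satisfies
\[
\langle n\rangle^{1/2}|G_n(y,y')|+|\partial_yG_n(y,y')|\le C\min\big(1,e^{-k_2(y-y')}\big).
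\]
Let $E_1(y)=\|\partial_\theta E\|_{H^{s+1/2}}+\|\partial_y\partial_\theta E\|_{H^s}$, which is a bounded function. By \eqref{f2},
\[
\|\partial_\theta f(U)\|_{H^s}\le C\epsilon^\alpha e^{-\alpha\gamma y}\big(r_2e^{-k_2y}+E_1\big).
\]
The boundary values with $n\le-1$ are controlled by \eqref{Wbound} with $j=2$. Thus, by Minkowski's inequality,
\[
\begin{aligned}
E_1(y)\le{}& C\epsilon^\alpha r_2e^{-k_2y}\\
&+C\epsilon^\alpha\int_0^\infty\min\big(1,e^{-k_2(y-y')}\big)e^{-\alpha\gamma y'}\big(r_2e^{-k_2y'}+E_1(y')\big)dy' .
\end{aligned}
\]
We multiply by $e^{k_2\min(y,y_0)}$, take the supremum over $y$, absorb the last term, and let $y_0\to\infty$. This gives $E_1\le C\epsilon^\alpha r_2e^{-k_2y}\le C\epsilon^\alpha\beta$.

For the mean value, let $E_0=|a_0-\beta_1|+|a_0'-\beta_1'|$. By \eqref{f1} and the bound just proved,
\[
E_0(y)\le C\epsilon^\alpha\int_0^\infty e^{-k_1|y-y'|}e^{-\alpha\gamma y'}\big(\beta(y')+E_0(y')\big)dy' .
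\]
We have $\beta(y')\le e^{k_1|y-y'|}\beta(y)$. We divide by $\max(\beta(y),\delta)$, take the supremum, and let $\delta\to0$. This gives $E_0\le C\epsilon^\alpha\beta$, and \eqref{tail} follows.

At a zero of $U$, \eqref{tail} gives $\beta_2e^{\im\theta}=-\beta_1+O(\epsilon^\alpha\beta)$. Hence $|\beta_1|\ge\beta/3$ and
\[
\partial_\theta U=-\im\beta_1+O(\epsilon^\alpha\beta),\qquad\partial_xU=(k_2-k_1)\beta_1+O(\epsilon^\alpha\beta).
\]
Again the zero is transversal.

\textit{Step 3.} Since $k_1>k_2$ and $r_2\neq0$, the term $\beta_2$ dominates for large $|x|$. So \eqref{tail} implies \eqref{hypU}. It also shows that the real function $U(0,x)$ has the sign of $\phi_2$ for large $|x|$. These signs are opposite at $+\infty$ and $-\infty$, so $U$ has a zero.
\end{proof}

\textit{Proof of \eqref{selection}.} By Theorem \ref{thm:1}, Lemma \ref{lem:zeros} and Theorem \ref{thm:3}, the set of limit points of $z(t)$ is contained in $\{z_1z_2=0\}$. This set is connected, and $\|\Phi[z]\|_{L^2}$ is constant on it. By Proposition \ref{prop:profile}(iii),
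\[
\frac d{dr}\|Q_j[r]\|^2_{L^2}=2r+O(r^{1+\alpha})>0\quad\text{for a.e.\ small }r>0 .
\]
Hence the limit set is either $\{0\}$ or a subset of a single circle in one of the two axes. So, for some $j$, $|z_j(t)|\to r_+$ and the other coordinate tends to $0$. With $\vartheta(t)=\arg z_j(t)$ we get $\Phi[z(t)]-e^{\im\vartheta(t)}Q_j[r_+]\to0$ in $L^2\cap L^\infty$. Since $\xi\to0$ locally uniformly, \eqref{selection} follows. \qed

\medskip
\textit{Proof of \eqref{scatt}.} Let $v_\pm$ be the odd extension of the restriction of $v=\varrho\xi$ to $\pm x>0$. Then $\im\dot v_\pm=-v_\pm''+f(v_\pm)+F_\pm$, where $F_\pm$ is odd. By \eqref{F1} and \eqref{closed}, $\|\langle x\rangle^2F_\pm\|_{L^2_tL^2_x}\le C\epsilon$.

For odd $\varphi$, Plancherel's theorem in $t$ gives
\[
\int_\R|e^{\im t\partial_x^2}\varphi(x)|^2dt=C\int_0^\infty\frac{\sin^2(\kappa x)}{\kappa}|\widehat\varphi(\kappa)|^2d\kappa\le C|x|\,\|\varphi\|_{L^2}^2 .
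\]
By duality, $\int_0^\infty e^{-\im t\partial_x^2}F_\pm dt$ converges in $L^2$. By the Strichartz estimates and the Christ--Kiselev lemma \cite{CK}, the Duhamel integral of $F_\pm$ is $O(\epsilon)$ in $L^4_tL^\infty_x$. For $p_1\ge2$ we have $\|f(v_\pm)\|_{L^1_tL^2_x}\le C\epsilon\|v_\pm\|^4_{L^4_tL^\infty_x}$. A continuity argument then gives $\|v_\pm\|_{L^4_tL^\infty_x}\le C\epsilon$. Therefore $v_\pm-e^{\im t\partial_x^2}\varphi_\pm\to0$ in $L^2$ for some $\varphi_\pm\in L^2$.

As $t\to+\infty$, the restriction of a free wave to $\pm x>0$ is asymptotic in $L^2$ to its part with positive, respectively negative, frequencies. Let $u_+$ be the sum of the positive frequency part of $\varphi_+$ and the negative frequency part of $\varphi_-$. Since $(1-\varrho)\xi\to0$ in $L^2$, we obtain \eqref{scatt}. \qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:3}

In this section constants may depend on $U$. We argue by contradiction, and suppose that the zero set $Z$ is nonempty and consists of transversal zeros. These are isolated and, by \eqref{hypU}, they lie in a compact set. So $Z=\{(\theta_j,x_j)\}$ is finite. Let $\ell_j:\R^2\to\C$ be the differential of $U$ at $(\theta_j,x_j)$. It is an invertible real linear map. With $m=e^{-k|x|}$ and $d=\min(1,\operatorname{dist}((\theta,x),Z))$, we have
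\begin{equation}\label{size}
C^{-1}md\le|U|\le Cmd .
\end{equation}
The Fourier coefficients $a_n$ of $U$ and $b_n$ of $f(U)$ satisfy \eqref{modes} with $\mu_n=\varpi-n\lambda$.

Let $p$ be the smallest exponent in \eqref{g} which is not an integer, and let $c_*$ be its coefficient. Write $f=f_0+f_1$, where $f_0$ collects the integer exponents and is a polynomial in $u$ and $\overline u$. For bounded $u\neq0$ and all $i\ge0$,
\[
|f_1^{(i)}(u)|\le C_i|u|^{2p+1-i},\qquad f_1(u)=c_*|u|^{2p}u+o(|u|^{2p+1})\quad\text{as }u\to0 .
\]
With $\chi$ as in Section \ref{sec:1}, let $U_M$ be obtained from $U$ by multiplying its $n$-th coefficient by $\chi(n/M)$. Let $\Delta_N$ be the multiplier $\widehat q(n/N)$, where $\widehat q(\tau)=\chi(\tau)-\chi(2\tau)$. Thus $\Delta_N$ is the convolution in $\theta$ with $Nq(N\cdot)$, and $q$ is a Schwartz function all of whose moments vanish. We fix $\sigma>0$ with
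\begin{equation}\label{sigma}
\sigma(2p+3)<1/2,\qquad(1-\sigma)(1+\varsigma)>1,
\end{equation}
and we set $Y=L^1(\R_x,L^2(\T))$. Finally, we define
\[
K_j(T,X)=c_*\int q(\tau)\,(|\ell_j|^{2p}\ell_j)(T-\tau,X)\,d\tau,
\]
\[
K_{j,N}(\theta,x)=N^{-2p-1}K_j\big(N(\theta-\theta_j),N(x-x_j)\big)\quad\text{for }|\theta-\theta_j|\le\pi .
\]

\begin{lemma}\label{lem:sing}
We have $|K_j|\le C(1+|T|+|X|)^{-3}$, and so $\|K_{j,N}\|_Y\le CN^{-2p-5/2}$. With $M=N^{1-\sigma}$,
\[
\Big\|\Delta_Nf(U_M)-\sum_jK_{j,N}\Big\|_Y=o(N^{-2p-5/2})\quad\text{as }N\to\infty .
\]
\end{lemma}

\begin{proof}
The function $f_0(U_M)$ has frequencies $O(M)$, so $\Delta_Nf_0(U_M)=0$ for large $N$. Let $\mathfrak f=f_1(U_M)$. By \eqref{hypU} and \eqref{sigma},
\begin{equation}\label{UM}
|U-U_M|\le CmM^{-1-\varsigma}=o(m/N),\qquad|\partial_\theta^iU_M|\le C_imM^{i-1}\quad(i\ge1).
\end{equation}
With \eqref{size} this gives
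\begin{equation}\label{crude}
|\mathfrak f|\le Cm^{2p+1}(d+1/N)^{2p+1}.
\end{equation}
Where $d\ge1/N$, $|U_M|$ is comparable to $md$, and the chain rule gives
\begin{equation}\label{chain}
|\partial_\theta^i\mathfrak f|\le C_i(md)^{2p+1}(d^{-1}+M)^i\quad(i\ge0).
\end{equation}
We claim that
\begin{equation}\label{dom}
|\Delta_N\mathfrak f|\le Cm^{2p+1}\big(N^{-2p-1}(1+Nd)^{-3}+N^{-2p-3}\big).
\end{equation}

If $Nd\le2$, this follows from \eqref{crude}, since $d$ is Lipschitz. If $Nd>2$, choose an integer $i_0\ge2p+4$ with $\sigma i_0\ge2p+3$. In the integral $\int Nq(N\tau)\mathfrak f(\theta-\tau,x)\,d\tau$ we may subtract from $\mathfrak f$ its Taylor polynomial of degree $i_0-1$ at $\theta$. By \eqref{chain}, the region $|\tau|\le d/2$ contributes at most
\[
C(md)^{2p+1}\big((Nd)^{-i_0}+N^{-\sigma i_0}\big).
\]
For $|\tau|>d/2$, both $\mathfrak f(\theta-\tau,x)$ and the polynomial are bounded by $C(md)^{2p+1}(N|\tau|)^{i_0}$. Since $q$ decays rapidly, this region contributes at most $C(md)^{2p+1}(Nd)^{-i_0}$. This proves \eqref{dom}.

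By \eqref{UM}, $NU_M(\theta_j+T/N,x_j+X/N)\to\ell_j(T,X)$ locally uniformly. Using \eqref{crude} to dominate the integrand, we deduce
\[
N^{2p+1}(\Delta_N\mathfrak f)(\theta_j+T/N,x_j+X/N)\to K_j(T,X).
\]
Passing to the limit in \eqref{dom} gives the bound on $K_j$. The last term of \eqref{dom} is $O(N^{-2p-3})$ in $Y$, and $(1+|T|+|X|)^{-3}\in L^1_XL^2_T$. So the lemma follows by dominated convergence.
\end{proof}

Next we show that the high frequencies of $U$ feed back into the source only at lower order.

\begin{lemma}\label{lem:feedback}
With $M=N^{1-\sigma}$, we have $\|f(U)-f(U_M)\|_Y=o(N^{-2p-5/2})$.
\end{lemma}

\begin{proof}
Let $\delta(M)=\sup_x\|(U-U_M)(\cdot,x)\|_{L^2(\T)}$. By \eqref{f1},
\[
\|f(U)-f(U_M)\|_Y\le C\delta(M)\int m^\alpha dx\le C\delta(M).
\]
Since $a_n$ decays, $a_n=-G^+_{\mu_n}b_n$ for large $|n|$ of either sign, and $|G^+_{\mu_n}|\le C|n|^{-1/2}$ by Lemma \ref{lem:green}. Minkowski's inequality and Lemma \ref{lem:sing} give
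\[
\sup_x\|\Delta_NU\|_{L^2(\T)}\le CN^{-1/2}\|\Delta_Nf(U)\|_Y\le CN^{-1/2}\big(N^{-2p-5/2}+\delta(N^{1-\sigma})\big).
\]
We have $U-U_M=\sum_{i\ge1}\Delta_{2^iM}U$. So if $\delta(M)=O(M^{-\beta})$ with $0<\beta\le2p+3$, the same bound holds with $\beta$ replaced by
\[
\min\big(2p+3,\ (1-\sigma)\beta+1/2\big).
\]
We can start from $\beta=1$. By \eqref{sigma}, finitely many steps lead to $\beta=2p+3$. Finally $(1-\sigma)(2p+3)>2p+5/2$, again by \eqref{sigma}.
\end{proof}

\textit{End of the proof of Theorem \ref{thm:3}.} For large positive $n$ let $\kappa_n=\sqrt{n\lambda-\varpi}$. Pair \eqref{modes} with the solution $e_{\mu_n}$ of Lemma \ref{lem:green}(a). Since $a_n$ and $a_n'$ decay, we obtain the condition that no radiation is emitted:
\begin{equation}\label{norad}
\int_\R b_n\,e_{\mu_n}\,dx=0 .
\end{equation}
By Lemmas \ref{lem:sing} and \ref{lem:feedback}, $\Delta_Nf(U)=\sum_jK_{j,N}+\rho_N$ with $\|\rho_N\|_Y=o(N^{-2p-5/2})$. We take the $n$-th Fourier coefficient of this identity for $N/2\le n\le2N$, and integrate it against $e_{\mu_n}$.

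By \eqref{norad}, the left hand side gives $0$. The $e_{\mu_n}$ are uniformly bounded, so the contribution of $\rho_N$ is $o(N^{-2p-5/2})$ in $\ell^2_n$. We have $K_j\in L^1(\R^2)$, $\kappa_n/N\to0$ and $e_{\mu_n}=e^{\im\kappa_nx}+o(1)$. Hence $K_{j,N}$ contributes, uniformly in $n$,
\[
N^{-2p-3}e^{-\im n\theta_j+\im\kappa_nx_j}\big(\Gamma_j(n/N)+o(1)\big),\qquad\Gamma_j(\tau)=\frac1{2\pi}\iint K_je^{-\im\tau T}dT\,dX .
\]
Therefore
\begin{equation}\label{meansq}
\lim_{N\to\infty}\frac1N\sum_{N/2\le n\le2N}\Big|\sum_j\Gamma_j(n/N)\,e^{-\im n\theta_j+\im\kappa_nx_j}\Big|^2=0 .
\end{equation}

We now compute $\Gamma_j$. For $\zeta\in\C=\R^2$ we have $(p+1)|\zeta|^{2p}\zeta=\partial_{\overline\zeta}|\zeta|^{2p+2}$. Away from the origin, the Fourier transform of $|\zeta|^{2p+2}$ at $\Xi\in\R^2$ is (see \cite{GS})
\[
2^{2p+4}\pi\,\frac{\Gamma(p+2)}{\Gamma(-p-1)}\,|\Xi|^{-2p-4}.
\]
The constant is not zero, precisely because $p$ is not an integer. The symbol of $\partial_{\overline\zeta}$ vanishes only at the origin, and $\ell_j$ is invertible. So the Fourier transform $\Lambda_j$ of $|\ell_j|^{2p}\ell_j$ is smooth and nowhere zero on $\R^2\setminus\{0\}$. It follows that
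\[
\Gamma_j(\tau)=(2\pi)^{-1}c_*\,\widehat q(\tau)\,\Lambda_j(\tau,0)
\]
is smooth and does not vanish identically on $[1/2,2]$.

It remains to see that different zeros cannot cancel each other. Expand the square in \eqref{meansq} and take $j\ne j'$. The function
\[
n\mapsto\Gamma_j(n/N)\overline{\Gamma_{j'}(n/N)}\,e^{\im\kappa_n(x_j-x_{j'})}
\]
has total variation $O(N^{1/2})$ on $[N/2,2N]$. If $\theta_j\ne\theta_{j'}$ in $\T$, summation by parts bounds the corresponding sum by $O(N^{1/2})$. If $\theta_j=\theta_{j'}$, then $x_j\neq x_{j'}$. In this case we replace the sum by an integral, with error $O(N^{1/2})$. The phase $\kappa_n(x_j-x_{j'})$ has a monotone derivative of size $N^{-1/2}$, so an integration by parts bounds the integral by $O(N^{1/2})$. Thus the limit in \eqref{meansq} equals
\[
\sum_j\int_{1/2}^2|\Gamma_j(\tau)|^2d\tau>0 ,
\]
and we have a contradiction. \qed

\appendix
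\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:green}]
For $\Re k\ge0$ let $J_\pm(x,k)$ be the solutions of $(H+k^2)J=0$ which equal $e^{\mp kx}$ for $\pm x\ge R$. Their Volterra integral equations give
\[
|e^{\pm kx}J_\pm|\le C,\qquad|e^{\pm kx}J_\pm'|\le C\langle k\rangle .
\]
These bounds hold for all $k$ when $\pm x\ge-R-2$. They hold for all $x$ when $|k|\ge\sqrt{c_0}$, and in this range $e^{\pm kx}J_\pm=1+O(1/|k|)$. The Wronskian $w(k)$ of $J_+$ and $J_-$ is analytic and equals $2k+O(1)$. By (H1), its only zeros in $\Re k\ge0$ are $\sqrt{\omega_1}$ and $\sqrt{\omega_2}$.

For (a) we use the basis $J_+(\cdot,\pm\im\kappa)$, whose Wronskian has modulus $2\kappa$, and we take $e_\mu=J_+(\cdot,-\im\kappa)$. For (b) we use the kernel
\[
G(x,x')=J_+(\max(x,x'),k)\,J_-(\min(x,x'),k)/w(k),\qquad k^2=\mu .
\]
When $|\mu-\omega_j|\le c_0$, the projected kernel is the Cauchy integral of $G$ over the circle of radius $2c_0$ around $\omega_j$, so it obeys the same bound.

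For (c), $y=GF$ because $y$ has compact support. For $x\in I$ and $|\mu-\omega_j|>c_0$, $j=1,2$, the kernels $G$ and $\partial_xG$ are bounded uniformly in $x'$ and $\mu$. When $|\mu-\omega_j|\le c_0$ we use instead $y=(y,\phi_j)\phi_j+G^+_\mu F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
Fix $\delta_0>0$ so small that the following holds whenever $|\varpi_j-\omega_j|\le\delta_0$. The numbers $\mu_n$ satisfy $|\mu_n|\ge4c_0$, their signs do not depend on $\varpi$, and $|\mu_n|$ is comparable to $\langle n\rangle$. Moreover $|\mu_n-\omega_j|\le c_0$ exactly when $n=j-1$.

For continuous functions of $x$ with values in $H^{s+1/2}(\T)$, set
\[
\|W\|_\pm=\sup_xe^{\pm\gamma x}\|W(\cdot,x)\|_{H^{s+1/2}(\T)} .
\]
Let $\mathcal G^\pm_\varpi$ act on the $n$-th Fourier coefficient as $G^\pm_{\mu_n}$. By Lemma \ref{lem:green} and Minkowski's inequality,
\begin{equation}\label{Gbound}
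\|\mathcal G_\varpi^\pm F\|_\pm+\sup_xe^{\pm\gamma x}\|\partial_x\mathcal G_\varpi^\pm F\|_{H^s}\le C\sup_xe^{\pm\gamma x}\|F(\cdot,x)\|_{H^s}.
\end{equation}
These operators commute with $D_1$ and $D_2$, and they satisfy the resolvent identity
\begin{equation}\label{resid}
\mathcal G^\pm_\varpi-\mathcal G^\pm_{\widetilde\varpi}=\sum_j(\widetilde\varpi_j-\varpi_j)\,\mathcal G^\pm_\varpi D_j\mathcal G^\pm_{\widetilde\varpi}.
\end{equation}

Given a small $r=(r_1,r_2)$, let $\mathcal B_r$ be the set of triples $(W^+,W^-,\varpi)$ such that $W^\pm$ have real Fourier coefficients, $\|D_jW^\pm\|_\pm\le r_j$ and $|\varpi_j-\omega_j|\le\delta_0$, with $\varpi_j=\omega_j$ if $r_j=0$. This set is complete for the distance
\[
\mathfrak d=\sum_\pm\|W^\pm-\widetilde W^\pm\|_\pm+\sum_jr_j|\varpi_j-\widetilde\varpi_j| .
\]
To an element of $\mathcal B_r$ we associate
\[
U=r_1\phi_1+r_2\phi_2e^{\im\theta}+\chi_+W^++\chi_-W^-,\qquad f(U)=\sum b_ne^{\im n\theta},
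\]
and we define a new triple by
\begin{equation}\label{map}
W_{\rm new}^\pm=-\mathcal G^\pm_\varpi f(U),\qquad r_j(\varpi_{j,\rm new}-\omega_j)=-(b_{j-1},\phi_j).
\end{equation}
The $b_n$ are real, because $U(-\theta,x)=\overline{U(\theta,x)}$.

By gauge invariance, $\im D_jf(U)=f'(U)\,\im D_jU$. Also $\|U\|_{C^1(\T)}\le C|r|e^{-\gamma|x|}$. So \eqref{f2} gives
\[
\|D_jf(U)\|_{H^s}\le C|r|^\alpha r_je^{-\gamma|x|}.
\]
Since $D_j$ acts as the identity on the mode $n=j-1$, we get $|(b_{j-1},\phi_j)|\le C|r|^\alpha r_j$. In particular the second equation in \eqref{map} is satisfied when $r_j=0$, and $|\varpi_{j,\rm new}-\omega_j|\le C|r|^\alpha$. By \eqref{Gbound}, $W^\pm_{\rm new}$ satisfies \eqref{Wbound}. Thus \eqref{map} maps $\mathcal B_r$ into itself.

Now take one element of $\mathcal B_r$ and one of $\mathcal B_{\widetilde r}$, and compute $\mathfrak d$ with the weights $\widetilde r_j$. By \eqref{resid},
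\[
W^\pm_{\rm new}-\widetilde W^\pm_{\rm new}=-\mathcal G^\pm_\varpi\big(f(U)-f(\widetilde U)\big)+\sum_j(\widetilde\varpi_j-\varpi_j)\,\mathcal G^\pm_\varpi D_j\widetilde W^\pm_{\rm new},
\]
and by \eqref{map}
\[
\widetilde r_j(\varpi_{j,\rm new}-\widetilde\varpi_{j,\rm new})=-(b_{j-1}-\widetilde b_{j-1},\phi_j)-(r_j-\widetilde r_j)(\varpi_{j,\rm new}-\omega_j).
\]
Using \eqref{f2}, \eqref{Gbound}, and \eqref{Wbound} for $\widetilde W^\pm_{\rm new}$, we obtain
\begin{equation}\label{contr}
\mathfrak d_{\rm new}\le C(|r|+|\widetilde r|)^\alpha\big(\mathfrak d+|r-\widetilde r|\big).
\end{equation}
For $r=\widetilde r$ this shows that \eqref{map} is a contraction.

At the fixed point, the coefficients $a_n^\pm$ of $r_1\phi_1+r_2\phi_2e^{\im\theta}+W^\pm$ satisfy $(H+\mu_n)a_n^\pm=-b_n$ for all $n$. For $n=0,1$ this uses the second equation in \eqref{map}. Define $\Psi^\pm$ by the formula in (ii). If $r_j=0$ then $D_jW^\pm=0$, so the definition does not depend on the choice of $\vartheta_j$. We obtain (i). We also obtain (ii), because $G_\mu^+=G_\mu^-$ for $\mu>0$.

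Applying \eqref{contr} to two fixed points gives
\[
\|W^\pm-\widetilde W^\pm\|_\pm+\widetilde r_j|\varpi_j-\widetilde\varpi_j|\le C(|r|+|\widetilde r|)^\alpha|r-\widetilde r| .
\]
This yields the bound on $\sS_t$ in (iii). Since $H^{s+1/2}(\T)\subset L^\infty$, it also yields the Lipschitz bound on $\Psi^\pm$ with respect to the moduli. By \eqref{Wbound}, $|\partial_{\vartheta_j}\Psi^\pm|\le C|r|^\alpha r_je^{\mp\gamma x}$. To compare $z$ and $z'$ we lower each modulus to the smaller of its two values, rotate the phases, and raise the moduli again. This proves (iii).
\end{proof}

\end{document}
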